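\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title{Cobordism maps on embedded contact homology without Seiberg--Witten theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Embedded contact homology (ECH) is defined by holomorphic curves, but its invariance and its general cobordism maps have been available only through Seiberg--Witten theory. The obstacle is that multiple covers can have negative ECH index. We remove these covers by inserting a small pole into the local Weierstrass polynomial of a holomorphic current. For every exact symplectic cobordism between nondegenerate contact three--manifolds, a mod $2$ count of the perturbed curves gives a map on filtered ECH. We prove the homotopy, composition and holomorphic curve properties of these maps. It follows, without gauge theory, that ECH over $\mathbb Z/2$ is an invariant of the contact structure.
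\end{abstract}

\section{Introduction and Main results}

Let $Y$ be a closed three--manifold with a nondegenerate contact form $\lambda$. Hutchings' \emph{embedded contact homology} is the contact counterpart of periodic Floer homology (PFH). Its complex is generated by sets of Reeb orbits, and its differential counts holomorphic currents of ECH index $I=1$ in $\R\times Y$ \cite{H2,HT1}. We recall the definition in Section \ref{s:prelim}. Taubes proved that ECH is isomorphic to a version of Seiberg--Witten Floer cohomology \cite{T}.

An \emph{exact symplectic cobordism} from $(Y_+,\lambda_+)$ to $(Y_-,\lambda_-)$ is a compact symplectic manifold $(X,d\lambda)$ with $\partial X=Y_+-Y_-$ and $\lambda|_{Y_\pm}=\lambda_\pm$. Let $\overline X$ be its completion by cylindrical ends. One would like to define a chain map by
\begin{equation}\label{naive}
\langle\phi\alpha,\beta\rangle=\#\{\text{holomorphic currents in $\overline X$ from $\alpha$ to $\beta$ with } I=0\}.
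\end{equation}
This fails in general. A multiple cover of a regular curve can have negative ECH index, and it survives every small change of the almost complex structure \cite[\S5.5]{H2}. In this paper we repair (\ref{naive}) for all exact cobordisms.

\paragraph{Sieves}
Consider a bidisc in $\overline X$ on which the almost complex structure is integrable. A current in good position is given there by a monic polynomial $Q(z,w)=w^m+a_1(z)w^{m-1}+\dots+a_m(z)$. We replace the equation $Q=0$ by
\[
Q(z,w)+\mu/z=0,
\]
where $\mu>0$ is small. The new polynomial never has a repeated factor. The number $\mu$ depends on the current, and it is switched off as the current leaves good position. A \emph{sieve} is a finite array of such bidiscs in the positive end, arranged so that every curve crossing the array is perturbed in one of them. A \emph{datum} is a choice of almost complex structure and of the sizes of the poles. The details are in Sections \ref{s:pert} and \ref{s:sieve}.

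\paragraph{Results}
We use $\mathbb Z/2$ coefficients. All contact forms are nondegenerate, and $L>0$ is a number which is not the action of an orbit set. We write $ECC^L$ for the subcomplex of action less than $L$, and $ECH^L$ for its homology. A pair $(\lambda,J)$ is \emph{$L$--flat} if it is standard near the elliptic orbits of action less than $L$ (Definition \ref{flat}). Every generic pair has flat approximations with the same complex $ECC^L$ (Theorem \ref{taubes}).

\begin{thm}\label{main}
Let $(X,\lambda)$ be an exact symplectic cobordism from $(Y_+,\lambda_+)$ to $(Y_-,\lambda_-)$, and let $J_\pm$ be generic.
\begin{enumerate}[label=\textbf{\Alph*.}]
\item Suppose that $(\lambda_\pm,J_\pm)$ are $L$--flat. Fix a sieve and a generic datum. Then every perturbed current whose positive ends have total action less than $L$ has $I\ge0$. Those with $I=0$ are finite in number and have no multiple components. Their count is a chain map
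\[
\phi:ECC^L(Y_+,\lambda_+,J_+)\to ECC^L(Y_-,\lambda_-,J_-).
\]
The induced map on homology is independent of the sieve and the datum.

\item In general, apply part A to sufficiently close flat approximations of the ends. The resulting map
\[
\Phi^L(X,\lambda):ECH^L(Y_+,\lambda_+,J_+)\to ECH^L(Y_-,\lambda_-,J_-)
\]
is independent of the approximations and has the following properties.
\begin{itemize}
\item \emph{Homotopy.} It is unchanged when $\lambda$ is deformed through Liouville forms with the same boundary values.
\item \emph{Inclusion.} It commutes with the maps $ECH^{L'}\to ECH^L$ for $L'<L$.
\item \emph{Composition.} $\Phi^L(X_2\circ X_1)=\Phi^L(X_2)\circ\Phi^L(X_1)$.
\item \emph{Trivial cobordisms.} For $([-a,0]\times Y,e^s\lambda)$, with the same complex structure on $\ker\lambda$ at both ends, it is induced by the inclusion $ECC^L(\lambda)\subset ECC^{e^aL}(\lambda)=ECC^L(e^{-a}\lambda)$.
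\item \emph{Holomorphic curves.} Let $J$ be compatible with $d\lambda$ on $X$ and equal to $J_\pm$ on the ends. Then $\Phi^L$ is induced by a chain map $\phi$ such that $\langle\phi\alpha,\beta\rangle=0$ unless there is a broken $J$--holomorphic current from $\alpha$ to $\beta$ with $I=0$. If the ends are $L$--flat and all such currents are unbroken, embedded and regular, then $\langle\phi\alpha,\beta\rangle$ is given by (\ref{naive}).
\end{itemize}
\end{enumerate}
\end{thm}

The proof uses no Seiberg--Witten theory. It therefore gives a holomorphic curve proof of the following invariance statement.

\begin{corollary}\label{inv}
Up to canonical isomorphism, $ECH^L(Y,\lambda,J)$ does not depend on $J$, and $ECH(Y,\lambda,J)$ depends only on the cooriented contact structure $\ker\lambda$. The isomorphisms respect the splitting over $H_1(Y)$.
\end{corollary}

\begin{remark}
Hutchings and Taubes \cite{HT2} constructed cobordism maps through Seiberg--Witten theory, and Corollary \ref{inv} was known by that route. Direct counts were known in special situations. Gerig \cite{G} treats a particular class of cobordisms, and Chen \cite{C1,C2} treats certain Lefschetz fibrations for PFH. In these works the covers of negative index are shown not to occur. The closest result is that of Rooney \cite{R}. He defines a chain map by counting curves and certain buildings when there are no elliptic orbits below the action bound, and he relies on \cite{HT2} for invariance. A direct count is also proposed in the preprint \cite{Alt}. A direct proof of invariance is still listed as unavailable in the recent paper \cite{MST}.
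\end{remark}

\begin{remark}
We do not prove that our maps equal those of \cite{HT2}. We also do not treat integer coefficients, the $U$ map, or non--exact cobordisms, which can contain closed curves.
\end{remark}

\paragraph{Motivations}
Our starting point is the first motivation given in \cite{C1}, which is to define cobordism maps by curves rather than by gauge theory. That paper succeeds for one family of cobordisms because the ECH index can be computed there. We wanted a mechanism that needs no information about the cobordism. We also wanted it to work in families and under neck stretching, since that is what a proof of invariance requires.

\paragraph{Idea of the proof}
First, a perturbed current is an honest holomorphic curve in a modified manifold, subject to a jet condition. The codimension of this condition equals the change in the ECH index, so the index inequality survives. Second, a current of bounded action is close to trivial cylinders somewhere in any long collar, and the sieve catches it there. The only multiple covers that escape lie in the positive end, where they have positive index. Third, near a flat elliptic orbit the coefficients of the Weierstrass polynomial satisfy a linear equation. In these coordinates gluing is an application of the implicit function theorem, and no obstruction bundle appears.

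Several ingredients are borrowed. Viewing a current as a section of a symmetric product, where it can be pushed off the diagonal, goes back to Donaldson--Smith and Usher \cite{DS,U}; see also \cite{ST}. The flat model is due to Taubes \cite{T}. Our treatment of jet conditions follows \cite{CM}, and gluing by boundary values follows \cite{KM}. The cancellation at hyperbolic orbits is that of \cite{HT1}.

\section{Preliminaries}\label{s:prelim}

\subsection{Review of the ECH index and embedded contact homology}

\paragraph{Orbit sets}
Let $R$ be the Reeb field of $\lambda$ and let $\xi=\ker\lambda$. An \emph{orbit set} $\alpha=\prod\alpha_i^{m_i}$ is a finite set of embedded Reeb orbits with positive multiplicities. Its action is $\A(\alpha)=\sum m_i\int_{\alpha_i}\lambda$. It is an \emph{ECH generator} if $m_i=1$ for all hyperbolic $\alpha_i$. Only finitely many orbit sets have action less than $L$. We fix $\hbar>0$ smaller than every nonzero difference of their actions.

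\paragraph{Almost complex structures}
An almost complex structure on a piece of $\R_s\times Y$ is \emph{adapted} if $J\partial_s=R$, $J\xi=\xi$, and $J|_\xi$ is compatible with $d\lambda$. It may depend on $s$. The distance between two adapted structures is the supremum of the hyperbolic distance between their restrictions to $\xi$. For a holomorphic current $C$ we have $d\lambda|_C\ge0$, and
\[
\A_C(s)=\int_{C\cap(\{s\}\times Y)}\lambda
\]
is nonnegative and nondecreasing. We call $\int_Cd\lambda$ the \emph{energy}.

An $\R$--invariant adapted $J$ is \emph{generic} if all simple curves are regular and the conditions of \cite{HT1} hold. The count of $I=1$ currents modulo translation then defines a differential $\partial$ on the span of the ECH generators. It strictly decreases action, and $\partial^2=0$ \cite{HT1}.

A structure $J$ on $\overline X$ is \emph{admissible} if it is compatible with $d\lambda$ on $X$, adapted on the ends, and equal to $J_\pm$ for $|s|$ large. We also allow $\overline X$ to consist of two cobordisms joined by a finite \emph{neck}, which is a piece of $\R\times Y_0$ on which $J$ is adapted. Let $\bar\lambda$ be the Liouville form on the compact pieces and the contact form on the cylindrical pieces. By exactness, every nonempty holomorphic curve in $\overline X$ has a positive end.

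\paragraph{The ECH index}
A holomorphic current is a finite sum of irreducible simple curves with positive integer multiplicities. Its ECH index is
\[
I=c_\tau+Q_\tau+\sum_i\sum_{k\le m_i}CZ_\tau(\alpha_i^k)-\sum_j\sum_{k\le n_j}CZ_\tau(\beta_j^k).
\]
It depends only on the orbit sets and on the relative homology class modulo torsion, and it is additive over levels. For a simple curve, $\ind$ is the Fredholm index and $\delta\ge0$ is the count of singularities, which vanishes exactly for embedded curves. Let $h$ be the number of ends at positive hyperbolic orbits, including even covers of negative hyperbolic orbits. We use the following results of Hutchings \cite[Theorems 4.15 and 5.1]{H1}, \cite[\S3]{H2}.

\begin{enumerate}[label=(I\arabic*)]
\item A simple curve satisfies the adjunction formula $c_\tau=\chi+Q_\tau+w_\tau-2\delta$, where $w_\tau$ is the writhe at the positive ends minus the writhe at the negative ends. Suppose that its positive ends at $\gamma$ have multiplicities $q_i$ with sum $m$. Then their writhe is at most
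\[
\textstyle\sum_{k\le m}CZ_\tau(\gamma^k)-\sum_iCZ_\tau(\gamma^{q_i}).
\]
At negative ends the opposite inequality holds. Hence $\ind+2\delta\le I$. If $\ind=I$, all writhe bounds are attained. In that case the multiplicities are $(1,\dots,1)$ at a positive hyperbolic orbit, and $(2,\dots,2)$ or $(2,\dots,2,1)$ at a negative hyperbolic orbit.

\item If $C$ and $C'$ have no common component, then $I(C+C')\ge I(C)+I(C')$. If $\Sigma$ is irreducible of genus $g$, then
\[
\textstyle I(d\Sigma)\ge dI(\Sigma)+\binom d2\big(2g-2+\ind\Sigma+h(\Sigma)\big).
\]

\item A simple curve has $\ind\equiv h \pmod 2$. If it joins ECH generators, then $\ind\equiv I\pmod 2$.

\item In a symplectization with generic $J$ we have $I(\sum d_i\Sigma_i)\ge\sum d_i\ind\Sigma_i$, and $\ind\Sigma_i\ge1$ unless $\Sigma_i$ is a trivial cylinder. A current with $I=1$ is the disjoint union of an embedded curve of index $1$ and trivial cylinders with multiplicities.
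\end{enumerate}
The proofs of (I1)--(I3) use only the asymptotics and positivity of intersections. They hold in any almost complex four--manifold with such ends.

\paragraph{Flat pairs}
\begin{definition}\label{flat}
A pair $(\lambda,J)$ is \emph{$L$--flat} if every embedded elliptic orbit of action $\ell<L$ has a neighborhood $(\R/\ell\mathbb Z)_t\times D_y$ in which, for some $\theta\in\R$,
\begin{equation}\label{model}
\lambda=(1-\theta|y|^2)dt+\tfrac i2(y\,d\bar y-\bar y\,dy),\qquad
\Lambda^{1,0}=\langle ds+i\lambda,\ dy-i\theta y\,dt\rangle .
\end{equation}
\end{definition}

Put $\sigma=s-|y|^2/2$, $\zeta=\sigma+it$ and $W=e^{\theta\sigma}y$. Then
\[
d\zeta=ds+i\lambda-\bar y(dy-i\theta y\,dt),\qquad dW=e^{\theta\sigma}(dy-i\theta y\,dt+\theta y\,d\zeta),
\]
so $(\zeta,W)$ are holomorphic coordinates. A current of degree $m$ near the trivial cylinder is therefore the same thing as a polynomial $y^m+a_1y^{m-1}+\dots+a_m$ whose coefficients are small and satisfy
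\begin{equation}\label{linear}
(\partial_\sigma+i\partial_t+k\theta)a_k=0 .
\end{equation}
The operators $i\partial_t+k\theta$ are invertible by nondegeneracy.

\begin{theorem}[Taubes {\cite[Proposition 2.5 and Appendix]{T}}]\label{taubes}
Given $\lambda$, a generic $J$, and $L$, there are generic $L$--flat pairs $(\lambda_n,J_n)$ with $\lambda_n\to\lambda$ in $C^1$ and $J_n\to J$ in $C^0$. They have the same Reeb orbits of action less than $L$ as $\lambda$, with the same actions and Conley--Zehnder indices, and the same complex $ECC^L$.
\end{theorem}

The convergence comes from the construction in that appendix. It changes $\lambda$ by $O(|y|^2)$, and $d\lambda$ and $J$ by $O(|y|)$, in arbitrarily thin tubes around the orbits, and then makes an arbitrarily small generic perturbation. The argument concerns holomorphic curves only. We need Theorem \ref{taubes} only to pass from flat ends to general ends.

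\subsection{Perturbed currents}\label{s:pert}

\paragraph{Boxes}
A \emph{box} is an embedded bidisc $B=\{|z|,|w|\le4\}$ in a cylindrical piece of $\overline X$, on which $J$ is the standard complex structure. It comes with an integer $M\ge1$ and an \emph{amplitude} $0\le\varepsilon_B\le4^{-M-1}$. Its \emph{core} and its \emph{guard} are
\[
K_B=\{|z|\le1,\,|w|\le2\},\qquad
G_B=\{|z|\le3,\,|w|=3\}\cup\{2\le|z|\le3,\,1\le|w|\le3\}.
\]
Fix a smooth function $\psi\ge0$ which equals $1$ within distance $1/8$ of $G_B$ and is supported within distance $1/4$. Fix a smooth $\kappa:\R\to[0,1]$ which equals $1$ near $0$ and vanishes on $[1/64,\infty)$.

For a holomorphic current $C$ defined outside $K_B$, put $e_B(C)=\int_C\psi\,\omega_{\rm std}$. We say that $B$ is \emph{clear} for $C$ if $e_B(C)\le1/64$. In that case $C$ misses $G_B$, by Lelong's inequality. So the part of $C$ in $\{2<|z|<3,\ |w|<3\}$ is a branched cover of the annulus, of some degree $m_B(C)$. Define
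\[
\mu_B(C)=\begin{cases}\varepsilon_B\,\kappa(e_B(C))&\text{if $B$ is clear and }1\le m_B(C)\le M,\\0&\text{otherwise.}\end{cases}
\]

\begin{definition}
Fix finitely many disjoint boxes. A \emph{perturbed current} from $\alpha$ to $\beta$ consists of a set $S$ of \emph{active} boxes and a $J$--holomorphic current $C$ in $\overline X\setminus\bigcup_{B\in S}K_B$, with positive ends at $\alpha$ and negative ends at $\beta$, such that:
\begin{enumerate}
\item $B\in S$ if and only if $\mu_B(C)>0$.
\item For $B\in S$, the part of $C$ in $\{|z|,|w|<3\}$ is the divisor over $1<|z|<3$ of
\begin{equation}\label{pole}
P(z,w)=Q(z,w)+\mu_B(C)/z .
\end{equation}
Here $Q$ is monic of degree $m_B(C)$ in $w$, with coefficients holomorphic on $|z|<3$.
\end{enumerate}
\end{definition}

If $B$ is clear and inactive, then (\ref{pole}) with $\mu_B=0$ describes $C$ on all of $\{|z|,|w|<3\}$. In either case the roots of $P$ over $2\le|z|<3$ satisfy $|w|<1$. Since $\mu_B\le4^{-M-1}$, the roots of $Q$ satisfy $|w|<5/4$ there, and hence everywhere by the maximum principle. It follows that the roots of $P$ over $|z|\ge1/2$ satisfy $|w|<3/2$.

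Closing $C$ up inside the active boxes gives a well defined relative homology class in $X$, and so an ECH index $I(C)$.

\paragraph{The holomorphic model}
For each $B\in S$, remove $G_B\cup\{|z|\le2,|w|\le3\}$ from $\overline X$, and attach
\[
V_B=(\{|z|<2\}\times\mathbb{CP}^1)\cup\{|z|<3,\ |w|<1\}
\]
along $\{2<|z|<3,\ |w|<1\}$. The result is a Hausdorff almost complex manifold $\widehat X_S$. The current $C$ extends to a holomorphic current $\widehat C$ in $\widehat X_S$, given in $V_B$ by $zQ+\mu_B=0$. It is compact apart from its cylindrical ends.

Put $v=1/w$ and $m=m_B(C)$. Then $\widehat C$ meets the fiber $z=0$ only at the \emph{pole} $z=v=0$. Near the pole it is a smooth graph
\begin{equation}\label{jet}
z=-\mu_B(C)\,v^m+O(v^{m+1}).
\end{equation}
Every component of $\widehat C\cap V_B$ meets that fiber. Hence \emph{$\widehat C\cap V_B$ is irreducible and has multiplicity one.}

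Conversely, a nearby curve which satisfies (\ref{jet}) has the form (\ref{pole}). Indeed, its $m$ roots are $O(|z|^{-1/m})$ as $z\to0$. So $a_1,\dots,a_{m-1}$ extend over $z=0$, and $a_m$ has a simple pole with residue $\mu_B$.

\paragraph{Energy and compactness}
\begin{lemma}\label{energy}
If the amplitudes are small enough, then every perturbed current from $\alpha$ to $\beta$ with $\A(\alpha)<L$ satisfies $\A(\beta)<L$, and $0\le\A_C(s)<L$ on all slices which miss the boxes. Away from the active cores its area is bounded, uniformly on the compact pieces and on all windows $[s,s+1]\times Y$. The required smallness does not depend on $J$ outside the boxes.
\end{lemma}
\begin{proof}
Let $f(|z|)$ be a cutoff function equal to $1$ for $|z|\le5/4$ and to $0$ for $|z|\ge7/4$. In each active box replace $\{P=0\}$ by $(1-f)\{P=0\}+f\{Q=0\}$. This gives a positive $(1,1)$--current $\widetilde C$ on all of $\overline X$. For a one--form $\vartheta$, Stokes' formula holds for $\widetilde C$ up to an error
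\[
\Big(\int_{P=0}-\int_{Q=0}\Big)df\wedge\vartheta
\]
from each active box. The polynomials $Q$ have bounded degree and bounded roots, so they form a normal family. A divisor depends continuously on its polynomial. Hence the error is bounded, and it tends to zero with $\varepsilon_B$, uniformly in $C$.

Take $\vartheta=\bar\lambda$. The form $d\bar\lambda$ is nonnegative on complex lines, and only finitely many actions lie below $L$. This gives the action bounds and the area bound on the compact pieces. On a window at height $s_0$, take $\vartheta=e^{s-s_0}\bar\lambda$.
\end{proof}

From now on the amplitudes are this small and $\A(\alpha)<L$. We topologize perturbed currents by weak convergence of $\widetilde C$.

\begin{lemma}\label{compact}
Let $C_n$ be perturbed currents from $\alpha$ to $\beta$, with fixed boxes and convergent amplitudes. Suppose that the forms $\bar\lambda_n$ converge uniformly in $C^1$ and that the admissible structures $J_n$ converge uniformly in $C^0$, to a smooth admissible limit. Suppose that the orbits of $\alpha,\beta$ and their Conley--Zehnder indices stay fixed.

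Then a subsequence converges to a \emph{broken current}. This consists of a perturbed current in $\overline X$ and finitely many nontrivial currents in the symplectizations, with matching orbit sets. If the length of a neck tends to infinity, there are two cobordism levels, possibly with symplectization levels between them. Between the levels, and beyond the outermost ones, $C_n$ is uniformly close to trivial cylinders. For large $n$ the class of $C_n$ is the sum of the classes of the levels modulo torsion. In particular, $I(C_n)$ is the sum of their indices.
\end{lemma}
\begin{proof}
We adapt the usual argument \cite[\S5.3]{H2}. We may assume that $S$ is constant. Away from the active cores, a subsequence converges to an integral cycle, by Lemma \ref{energy} and Federer--Fleming compactness. The limit is calibrated by a symplectic form compatible with $J$, and such a cycle is a holomorphic current \cite{RT}. The supports converge by the monotonicity inequality, whose constants depend only on $C^0$ data.

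We may assume that the polynomials $Q$ converge. The numbers $e_B$ and $\mu_B$ converge to those of the limit. If $\mu_B\to0$ in an active box, we fill that box with $\{Q=0\}$. Thus the limit is a perturbed current. The same argument applies to translates along the cylindrical pieces.

A current on $\R\times Y$ with $\A_C\le L$ and zero energy is a union of trivial cylinders. More generally:
\begin{equation}\label{gap}
\text{if $\A_C\le L$ and $\textstyle\int_Cd\lambda\le\hbar$, then $C$ is a union of trivial cylinders.}
\end{equation}
This holds for any adapted $J$ which is $\R$--invariant for $|s|$ large. Indeed, the translates of $C$ towards $\pm\infty$ subconverge to currents of zero energy. So the energy of $C$ is a difference of two actions, and it must vanish.

Now extract nontrivial limits of translates of $C_n$. Each has energy greater than $\hbar$, so the process stops. All remaining sequences of translates subconverge to trivial cylinders. The limiting orbit set is constant along each gap, because orbit sets are discrete.

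Integrating closed two--forms which vanish near the orbits shows that the real homology classes converge. They lie in a lattice, so they stabilize. Apply this to each component of $\widehat C_n$. Then adjunction and the writhe bound give a bound on its genus. A map of nonzero degree does not increase genus, so the levels have finite genus. They are therefore finite energy curves of the usual kind.
\end{proof}

\subsection{Sieves}\label{s:sieve}

In this subsection $(\lambda_+,J_+)$ is generic and $L$--flat.

\begin{lemma}\label{near}
There is $\nu_0>0$ with the following property. Let $J$ be adapted on $\R\times Y_+$, within $\nu_0$ of $J_+$, and equal to $J_+$ for $|s|$ large. Let $\Sigma$ be a nonempty $J$--holomorphic curve with no negative ends, such that the ends of $d\Sigma$ have total action less than $L$. Then $I(d\Sigma)\ge d$.
\end{lemma}
\begin{proof}
Otherwise there are counterexamples $\Sigma_n$ with $J_n\to J_+$, and with $d$ and the orbit set fixed. They converge to a broken $J_+$--holomorphic current with at least one nontrivial level. Multiply all levels by $d$. Then (I4) and Lemma \ref{compact} give $I(d\Sigma_n)\ge d$ for large $n$.
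\end{proof}

The normal operator of a trivial cylinder is $\partial_s+J\nabla_t$, where $\nabla$ is the linearized Reeb flow. It is invertible for $J=J_+$. We take $\nu_0$ so small that it stays invertible over each embedded orbit of action less than $L$.

We now put one box on each such orbit $\gamma$, at height $s=0$. If $\gamma$ is elliptic, we use the coordinates (\ref{model}). If $\gamma$ is hyperbolic, choose Darboux coordinates at a point of $\gamma$. We may assume that $\lambda$ has the form (\ref{model}) with $\theta=0$, and that $J_+$ has the form (\ref{model}) at the origin. Change $J_+|_\xi$ near this point of $\R\times Y_+$ so that (\ref{model}) holds on a neighborhood. This change can be made arbitrarily small in $C^0$, and we make it smaller than $\nu_0/2$.

In both cases the box has coordinates $(z,w)=(\zeta,W)/c$. We take $c>0$ so small that the boxes are disjoint, lie in $|s|<1$, and meet the trivial cylinders of action less than $L$ only along their own axes $w=0$. We take $M\ge L/\A(\gamma)$ for all $\gamma$. The boxes together with the modified structure $J^1$ form a \emph{layer}.

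\begin{lemma}\label{window}
Given a layer, there are $T>1$, $\varepsilon_0>0$ and $\nu_1\in(0,\nu_0/2)$ with the following property. Let $J$ be adapted on $[-T,T]\times Y_+$, within $\nu_1$ of $J^1$, and equal to $J^1$ on the boxes. Let the amplitudes be at most $\varepsilon_0$. Let $C$ be a perturbed current in this region with $\A_C(T)\le L$ and $\A_C(T)-\A_C(-T)\le\hbar$. Then:
\begin{enumerate}
\item $e_B(C)=0$ and $m_B(C)\le M$ for every box.
\item If an unperturbed holomorphic subcurrent of $C$ meets $\{0\}\times Y_+$, then it meets $\{2<|z|<3,\ |w|<1\}$ in some box.
\end{enumerate}
\end{lemma}
\begin{proof}
Take counterexamples with $T\to\infty$ and $\varepsilon_0,\nu_1\to0$. As in Lemmas \ref{energy} and \ref{compact}, they subconverge, together with their supports, to a $J^1$--holomorphic current of energy at most $\hbar$. By (\ref{gap}) it is a union of trivial cylinders of total action less than $L$. These miss the support of $\psi$, so (1) holds for large $n$. A sequence of subcurrents as in (2) subconverges to a nonempty union of these cylinders. This contains the axis of a box, so (2) holds for large $n$.
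\end{proof}

\begin{definition}
A \emph{sieve} consists of $N>L/\hbar$ translates of a layer, centered in consecutive \emph{windows} of length $2T$ in the positive end. Let $J^\flat$ be the resulting adapted structure.

A \emph{datum} is an admissible $J$ together with positive amplitudes as in Lemmas \ref{energy} and \ref{window}. On the windows $J$ is within $\nu_1$ of $J^\flat$, and on the boxes it equals $J^\flat$. On the rest of the ends it equals $J_\pm$. If there is a neck, it may carry a second sieve, whose amplitudes are allowed to vanish.
\end{definition}

The data for a given sieve form a path connected space. A sieve for $L$ has all the required properties for any $L'<L$, and we also count it as a sieve for $L'$.

\section{A lower bound for the ECH index}\label{s:index}

From now on the ends are $L$--flat, unless we say otherwise. We consider either a single datum ($k=0$) or a path of data with generic endpoints ($k=1$). If $\widehat C$ is simple, put
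\[
\ind C=\ind\widehat C-\sum_{B\in S}2(m_B+1).
\]
Condition (\ref{jet}) consists of $m_B+1$ complex equations at each pole. We call $C$ \emph{regular} if the linearized Cauchy--Riemann operator of $\widehat C$ is onto, and the linearization of these equations is onto when restricted to its kernel. For $k=1$ the parameter is included among the variables.

\begin{theorem}\label{index}
For a generic datum or path, every perturbed current $C$ from $\alpha$ to $\beta$ has $I(C)\ge-k$. Suppose that $I(C)=-k$, or that $I(C)=1-k$ and $\alpha,\beta$ are ECH generators. Then $\widehat C$ is embedded with multiplicity one, $C$ is regular, and $\ind C=I(C)$.
\end{theorem}

\subsection{Proof of Theorem \ref{index}}

Write $\widehat C=\widehat C_0+\sum d_i\Sigma_i$, where $\widehat C_0$ is the union of the components of multiplicity one and each $d_i\ge2$. Every component which meets some $V_B$ belongs to $\widehat C_0$.

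\paragraph{The index of the model}
\begin{lemma}\label{formula}
$I(\widehat C)=I(C)+\sum_{B\in S}2(m_B+1)$.
\end{lemma}
\begin{proof}
Close $C$ up by a chain in each $\{|z|\le1,|w|<2\}$. The result $C'$ lies in both $\overline X$ and $\widehat X_S$. In $V_B$ the difference $\widehat C-C'$ is a cycle which meets $\{v=0\}$ once, so it is homologous to the fiber $F=\mathbb{CP}^1$. We have $c_1(F)=2$, $F\cdot F=0$ and $F\cdot C'=m_B$. Hence adding $F$ changes $c_\tau+Q_\tau$ by $2+2m_B$.
\end{proof}

\paragraph{Transversality}
Fix $S$, the multiplicities $d_i$, and the topological type, ends and homology class of each component. The corresponding \emph{stratum} is the space of simple curves $\widehat C_0\cup\bigcup\Sigma_i$ in $\widehat X_S$ which satisfy (\ref{jet}), with $\mu_B>0$, for all $B\in S$. Here $e_B$ is computed outside the cores and with the multiplicities $d_i$. It is a smooth function of the curve. There are countably many strata, and every perturbed current belongs to one of them.

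\begin{lemma}\label{trans}
For a generic datum or path, each stratum is cut out transversely and has dimension
\[
D=\ind\widehat C_0+\sum_i\ind\Sigma_i-\sum_{B\in S}2(m_B+1)+k .
\]
It suffices to perturb the positive amplitudes, and to perturb $J$ in the compact pieces and in the windows outside the boxes.
\end{lemma}
\begin{proof}
A component which lies entirely in an $\R$--invariant region is regular, and it has no pole. Every other component meets the region where $J$ varies, since no component is contained in a box. We claim that it has an open set on which variations of $J$ span the normal direction.

In a compact piece this holds at every embedded point. In a window it holds at every embedded point where the curve is transverse to both $\xi$ and $\langle\partial_s,R\rangle$. A curve cannot be tangent to $\xi$ on an open set. If it is tangent to $\langle\partial_s,R\rangle$ on an open set, then by unique continuation it follows a cylinder over a Reeb trajectory. Such a cylinder has no pole and runs into a compact piece. This proves the claim. As in \cite{Dr}, the universal moduli space without the conditions (\ref{jet}) is now a Banach manifold.

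Write each nearby curve as a graph $z=g(v)$ near each pole. We claim that the $m_B$--jets of the functions $g$ at $v=0$ define a submersion on this Banach manifold. If not, there are a distribution $\eta$ and a nonzero linear combination $j$ of the jets such that
\[
\langle\eta,\mathcal Du\rangle+j(u)=0\quad\text{for all }u,
\]
where $\mathcal D$ is the linearized operator, and $\eta$ annihilates the variations of $J$. Away from the poles $\eta$ solves the adjoint equation. It vanishes on an open set of each component that has a pole, so on these components it is supported at the poles. Near a pole $J$ is integrable, so we may take $u$ holomorphic there with arbitrary jet. This gives $j=0$, a contradiction.

It remains to account for the dependence of $\mu_B=\varepsilon_B\kappa(e_B)$ on the curve. Since $\kappa(e_B)>0$ for $B\in S$, any variation of $\kappa(e_B)$ can be cancelled by a variation of $\varepsilon_B$. So the equations (\ref{jet}) are transverse once the amplitudes are included among the parameters. The Sard--Smale theorem completes the proof.
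\end{proof}

\paragraph{Multiple covers}
\begin{lemma}\label{covers}
For each $i$ we have $I(d_i\Sigma_i)\ge\ind\Sigma_i+1$. If $\alpha$ is an ECH generator, then $I(d_i\Sigma_i)\ge\ind\Sigma_i+2$.
\end{lemma}
\begin{proof}
The curve $\Sigma_i$ misses every $V_B$, so it is an unperturbed curve in $\overline X$. In particular it has a positive end.

We show that it is contained in $(0,\infty)\times Y_+$. If not, it crosses every window of the sieve. Since $0\le\A_C<L$ and $N>L/\hbar$, the function $\A_C$ increases by at most $\hbar$ across one of the windows. By Lemma \ref{window}, $\Sigma_i$ meets $\{2<|z|<3,|w|<1\}$ in a box with $e_B(C)=0$ and $1\le m_B(C)\le M$. This box is active, so $\Sigma_i$ meets $V_B$. This is a contradiction.

Lemma \ref{near} now gives $I(d_i\Sigma_i)\ge2$, which suffices if $\ind\Sigma_i\le0$. If $\ind\Sigma_i\ge1$, then $\ind\Sigma_i+h(\Sigma_i)\ge2$ by (I3). So (I1) and (I2) give $I(d_i\Sigma_i)\ge2\ind\Sigma_i$. Finally, if $\alpha$ is a generator, then $\Sigma_i$ has no hyperbolic ends because $d_i\ge2$. In that case $\ind\Sigma_i$ is even.
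\end{proof}

\begin{proof}[Proof of Theorem \ref{index}]
By (I1), (I2) and Lemma \ref{formula},
\[
I(C)+k\ \ge\ D+2\delta(\widehat C_0)+\sum_i\big(I(d_i\Sigma_i)-\ind\Sigma_i\big).
\]
Here $D\ge0$ by Lemma \ref{trans}, and each term of the sum is positive by Lemma \ref{covers}. So $I(C)\ge-k$. If equality holds, then the sum is empty and $D=\delta=0$. If $I(C)+k=1$ and $\alpha,\beta$ are generators, then again the sum is empty and $\delta=0$. In this case (I3) gives $D=1$.
\end{proof}

\section{Gluing}\label{s:glue}

Theorem \ref{index} controls each stratum separately. We must still fit the strata together where some $\mu_B$ tends to zero, and describe the moduli space near a broken current. For both purposes we cut the curves and match their boundary values.

\subsection{Necks}

Fix an orbit set of action less than $L$, and a partition of the multiplicity of each of its hyperbolic orbits. Near an elliptic orbit we describe a current by its polynomial. Near a hyperbolic orbit $\gamma$ we put $\sigma=s$ and consider unions of graphs, with one graph over $\R\times\gamma^q$ for each part $q$. Let $\mathbf a$ be the collection of all these coefficients and graphs. The holomorphic curve equation takes the form
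\begin{equation}\label{neckeq}
\partial_\sigma\mathbf a+A\mathbf a+\mathfrak n(t,\mathbf a,\nabla\mathbf a)=0 .
\end{equation}
Here $A$ is an invertible self--adjoint first order operator on a union of circles, and $\mathfrak n$ vanishes to second order at zero. By (\ref{linear}), $\mathfrak n=0$ on the elliptic factors.

Let $H$ be the space of $H^{5/2}$ boundary values. Let $\Pi^\pm$ be the projections onto the positive and negative spectral subspaces $H^\pm$ of $A$.

\begin{lemma}\label{neck}
There are a ball about $0$ in $H$ and a constant $c>0$ with the following properties.
\begin{enumerate}
\item For $\rho\in[1,\infty]$ and $(b^+,b^-)$ in the ball, (\ref{neckeq}) has a unique solution on $[0,\rho]$ of $H^3$ norm less than $c$ with $\Pi^+\mathbf a(0)=b^+$ and $\Pi^-\mathbf a(\rho)=b^-$. For $\rho=\infty$ this means a pair of solutions, on $[0,\infty)$ and $(-\infty,0]$.
\item The maps $\Gamma_\rho(b^+,b^-)=(\Pi^-\mathbf a(0),\Pi^+\mathbf a(\rho))$ are smooth. As $\rho\to\infty$ they converge in $C^1$ to $\Gamma_\infty=(\Gamma^+(b^+),\Gamma^-(b^-))$.
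\item Every $H^3$ solution whose $C^3$ norm is below a constant independent of $\rho$ is one of these solutions.
\end{enumerate}
\end{lemma}
\begin{proof}
Expansion in eigenfunctions of $A$ shows that
\[
\mathbf a\mapsto(\partial_\sigma\mathbf a+A\mathbf a,\ \Pi^+\mathbf a(0),\ \Pi^-\mathbf a(\rho))
\]
is an isomorphism $H^3\to H^2\oplus H$, with inverse bounded independently of $\rho$. The map $\mathfrak n:H^3\to H^2$ is smooth, with bounds independent of $\rho$. The inverse function theorem gives (1), together with uniform $C^2$ bounds on $\Gamma_\rho$.

The same argument with a small exponential weight shows that the solutions $\mathbf a_\pm$ for $\rho=\infty$ decay exponentially, uniformly on the ball. So $\mathbf a_+(\sigma)+\mathbf a_-(\sigma-\rho)$ solves the problem on $[0,\rho]$ up to an exponentially small error. Hence $\Gamma_\rho\to\Gamma_\infty$ uniformly. The $C^2$ bounds give $C^1$ convergence on a smaller ball.

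Statement (3) follows from the linear estimate and the bound $\|\mathfrak n(\mathbf a)\|_{H^2}\le C\|\mathbf a\|_{C^3}\|\mathbf a\|_{H^3}$.
\end{proof}

\subsection{The local model}

\begin{definition}
A level $C$ is \emph{tidy} if it attains the writhe bound at every hyperbolic orbit and is of one of the following two kinds:
\begin{enumerate}
\item a perturbed current such that $\widehat C$ is embedded with multiplicity one;
\item a current in a symplectization which is the disjoint union of an embedded curve and elliptic trivial cylinders with multiplicities. We call the latter \emph{clusters}.
\end{enumerate}
\end{definition}

The embedded currents of Theorem \ref{index} are tidy, by (I1) and Lemma \ref{formula}. So is an $I=1$ current in a symplectization, provided that one of its two orbit sets is a generator. Indeed, its hyperbolic trivial cylinders then have multiplicity one. Together with the nontrivial component they form a regular embedded curve, which has $\ind=I=1$ by (I1) and (I2).

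Let $C$ be tidy. Cut off its ends at $\sigma=\pm\sigma_0$, where $\sigma_0$ is so large that the ends lie beyond the sieve and satisfy Lemma \ref{neck}(3). In each clear box with $m_B\ge1$, choose $r\in(1,3/2)$ such that $P$ has distinct roots over $|z|=r$, and remove the part of $\{P=0\}$ over $|z|<r$. Apart from the clusters, what remains is a compact embedded surface $C^\circ$. Every component of $C^\circ$ has boundary, by exactness.

Choose a tubular neighborhood of $C^\circ$ whose fibers near the cuts are the discs on which $z$, or $(\sigma,t)$, is constant. Let $\N$ be the space of holomorphic $H^3$ graphs over $C^\circ$, times the space of $H^3$ solutions of (\ref{linear}) on $[-\sigma_0,\sigma_0]$ for each cluster. If $k=1$ and $C$ is a cobordism level, we include the parameter. A Cauchy--Riemann operator on $C^\circ$ with no boundary condition is onto. So $\N$ is a Hilbert manifold near the point $x_0$ given by $C$.

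A point $x\in\N$ has boundary values $b_\pm(x)$ at the two ends. At an elliptic orbit these are the coefficients of the product of the polynomial of the sheets and the polynomial of the cluster. It also has boundary values $b_B(x)$, the coefficients of its polynomial over $|z|=r$. These maps are smooth, because $H^{5/2}(S^1)$ is an algebra. The functions $\mu_B(x)$ are smooth too, since the removed parts do not contribute to $e_B$. Let $\Pi_{<0}$ be the projection onto negative powers of $z$, and define
\[
\F(x)=\Big(\ \Pi_{<0}b_B-(0,\dots,0,\mu_B/z),\quad
\Pi^-b_+-\Gamma^+(\Pi^+b_+),\quad
\Pi^+b_--\Gamma^-(\Pi^-b_-)\ \Big).
\]
There is one component of the first kind for each box that was cut. It vanishes exactly when $x$ extends into the box in the form (\ref{pole}). \emph{This is true whether or not $\mu_B(x)$ is zero.} The last two components vanish when $x$ extends over the ends. Boxes which are not clear for $C$ stay inactive nearby. Thus every zero of $\F$ near $x_0$ determines a perturbed current with the same ends and homology class as $C$.

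\begin{lemma}\label{onto}
Suppose that $C_n$ converges to a possibly broken current with tidy levels, and that the data converge smoothly. For large $n$, the current $C_n$ consists of points of the manifolds $\N$, which converge to the base points, joined and capped by solutions from Lemma \ref{neck}. In particular, the zeros of $\F$ near $x_0$ parametrize a neighborhood of $C$ in the moduli space.
\end{lemma}
\begin{proof}
Near $C^\circ$ the limit is embedded with multiplicity one. By Allard's theorem \cite{A} and elliptic regularity, $C_n$ converges smoothly there as a graph. Apart from the boxes, the rest of $C_n$ lies in thin tubes around the orbits. In an elliptic tube it is given by a small solution of (\ref{linear}), as required.

Let $\Sigma$ be a piece in the tube of a hyperbolic orbit $\gamma$, of total multiplicity $m$. It lies between two cuts, or between a cut and infinity. Each boundary circle and each end has positive degree over $\gamma$. So each component of $\Sigma$ reaches both the top and the bottom. It therefore has multiplicity one and $\chi\le0$.

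Write $CZ_\tau(\gamma^j)=jp$. The writhe bound at $\gamma$ is then $p\,m(m-1)/2$, whatever the partition. The braid at a cut has exactly this writhe, since the levels are tidy. The braid at $+\infty$ has at most this writhe, and the braid at $-\infty$ has at least this writhe. Adjunction in the tube gives
\[
-\chi(\Sigma)+2\delta(\Sigma)=w_\tau(\text{top})-w_\tau(\text{bottom})\le0 .
\]
Hence $\Sigma$ is a union of annuli.

Lift an annulus of degree $q$ to the $q$--fold cover of the tube, where it has degree one. On any sequence of unit windows, the lifts subconverge to a single sheet of multiplicity one. This sheet is either part of an end of a level or the trivial cylinder. By Allard's theorem the annulus is a graph of small $C^3$ norm. Now apply Lemma \ref{neck}(3).
\end{proof}

\begin{prop}\label{local}
If $C$ is tidy and its embedded part is regular, then $d\F$ is onto at $x_0$. For the embedded currents of Theorem \ref{index} its kernel has dimension $I(C)+k$. For a tidy $I=1$ current in a symplectization its kernel is spanned by translation.
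\end{prop}
\begin{proof}
Let $b$ be an element of the target, viewed as a variation of the boundary values. Along the cuts the sheets are distinct from each other and from the clusters. So the map from sheets and clusters to the polynomial has invertible derivative. Thus $b$ determines a normal section $b'$ along $\partial C^\circ$, and boundary values for the clusters.

Let $\mathcal D$ be the normal operator. Choose an $H^3$ section $u_1$ over $C^\circ$ with boundary value $b'$, such that $\mathcal Du_1$ and its normal derivative vanish on $\partial C^\circ$. This is possible because these two conditions just prescribe the first two normal derivatives of $u_1$. Extend $u_1$ and $\mathcal Du_1$ by zero. The second extension is in $H^2$.

By regularity there is an $H^3$ section $u_2$ over the whole embedded curve such that $\mathcal Du_2=-\mathcal Du_1$ and $u=u_1+u_2$ satisfies the linearization of (\ref{jet}). For $k=1$, $u_2$ includes a variation of the parameter. Then $u$ solves the linearized equation away from the cuts and jumps by $b'$ across them. We do the same for each cluster, using the invertibility of the operator (\ref{linear}) on the full cylinder.

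On the ends, $u$ gives a decaying solution of the linearization of (\ref{neckeq}). Its boundary value is therefore tangent to the graph of $\Gamma^\pm$. Inside a box, $u$ gives a variation of $P$ which is holomorphic for $z\ne0$. This is true at the branch points too, because a holomorphic normal field integrates locally to a holomorphic family of curves. In an active box, the linearization of (\ref{jet}) says that the polar part of this variation is $d\mu_B(u)/z$. In an inactive box there is no polar part, and $d\mu_B=0$ because the nonnegative function $\mu_B$ vanishes at $x_0$. So only the jumps contribute to $d\F$, and $d\F(u|_{C^\circ})=b$.

Thus $\F^{-1}(0)$ is a manifold near $x_0$, modelled on $\ker d\F$. Let $e\in\{0,1\}$ be the asserted dimension. The same computation with $b=0$ shows that the kernel contains the tangent space of the stratum, or the translation. So its dimension is at least $e$.

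On the other hand, all nearby zeros of $\F$ have the same orbit sets and ECH index as $C$. By Theorem \ref{index} or (I4), they lie in countably many manifolds of dimension $e$. By Baire's theorem and invariance of domain, such a set contains no ball of dimension $e+1$.
\end{proof}

\subsection{The gluing theorem}

For a symplectization level we replace $\N$ by a slice $\{x:\int_x\varpi=\int_C\varpi\}$. Here $\varpi$ is a two--form supported near a point of the nontrivial component, chosen so that the integral has nonzero derivative under translation. We call a tidy level \emph{rigid} if $d\F$ is now an isomorphism. By Proposition \ref{local}, the perturbed currents with $I=-k$ and the tidy $I=1$ currents in a symplectization are rigid.

Let $C^+$ and $C^-$ be rigid levels, at least one of which is a cobordism level. Suppose that the negative orbit set $\alpha'$ of $C^+$ is the positive orbit set of $C^-$. A \emph{matching} pairs their ends at the hyperbolic orbits of $\alpha'$, and identifies the covering circles of each pair over the orbit. No choice is made at the elliptic orbits.

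If $\alpha'$ is a generator, there is exactly one matching. Suppose that the embedded parts of both levels have $\ind=I$. By (I1), a positive hyperbolic orbit of multiplicity $m$ contributes a factor $m!$ to the number of matchings. A negative hyperbolic orbit contributes $2^jj!$, where $j=\lfloor m/2\rfloor$. Hence in this case
\begin{equation}\label{parity}
\text{the number of matchings is odd if and only if $\alpha'$ is an ECH generator.}
\end{equation}

\begin{theorem}\label{gluing}
For each matching and each large $\rho$, there is exactly one perturbed current near $(C^+,C^-)$ in which the two levels are joined by a neck of length $\rho$ according to the matching. These currents are distinct and depend continuously on $\rho$. Any sequence converging to $(C^+,C^-)$ eventually consists of such currents. Existence and uniqueness persist under small smooth changes of the data on the two levels.
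\end{theorem}
\begin{proof}
The matching identifies the two spaces $H$ at $\alpha'$. On $\N^+\times\N^-$, impose all the equations $\F=0$ except the two at $\alpha'$. Replace those two by
\[
\big(\Pi^-b_+(x^-),\ \Pi^+b_-(x^+)\big)=\Gamma_\rho\big(\Pi^+b_+(x^-),\ \Pi^-b_-(x^+)\big).
\]
A solution consists of holomorphic pieces with equal boundary values, and these join to form a perturbed current. For $\rho=\infty$ the system is $\F(x^+)=\F(x^-)=0$, whose derivative at the base point is an isomorphism. By Lemma \ref{neck}(2), the system for large $\rho$ is $C^1$--close to this one. So it has a unique solution in a fixed neighborhood, and this solution tends to the base point. The same holds after a small change of the data.

Suppose that $C_n$ converges to $(C^+,C^-)$. If there is a symplectization level, adjust its translation so that it lies on the slice. Then Lemma \ref{onto} shows that $C_n$ is one of our solutions for large $n$.

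Finally, the slice condition determines the translation locally, and a nontrivial level is not equal to a nonzero translate of itself. So for large $\rho$ a glued current determines $\rho$, the two levels and the matching.
\end{proof}

\section{Proof of the main results}

\subsection{Cobordism maps}\label{s:maps}

Fix a sieve $E$. Let $\mathcal M_i(\alpha,\beta)$ be the space of perturbed currents from $\alpha$ to $\beta$ with $I=i$.

\paragraph{The chain map}
Fix a generic datum. Cobordism levels have $I\ge0$, and nontrivial symplectization levels have $I\ge1$. So $\mathcal M_0(\alpha,\beta)$ is compact by Lemma \ref{compact}. It is discrete by Lemma \ref{onto} and Proposition \ref{local}, hence finite. In the same way, there are only finitely many tidy $I=1$ currents modulo translation in each symplectization. For generators $\alpha,\beta$ we define
\[
\langle\phi\alpha,\beta\rangle=\#\mathcal M_0(\alpha,\beta)\bmod 2 .
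\]

By Lemma \ref{onto} and Proposition \ref{local}, $\mathcal M_1(\alpha,\beta)$ is a one--manifold. A sequence in it with no convergent subsequence subconverges to a cobordism level with $I=0$ and one symplectization level with $I=1$. Both are rigid. By Theorem \ref{gluing}, the ends of the one--manifold correspond to such pairs together with a matching. The number of ends is even, so (\ref{parity}) gives $\partial\phi+\phi\partial=0$.

\paragraph{Homotopy}
Join two generic data by a generic path. The Liouville form may vary along the path; we then identify the collars of $\partial X$ by an isotopy. The currents with $I=-1$ form a finite set, and their count defines a map $K$.

The currents with $I=0$ between two generators form a one--manifold, whose boundary is counted by $\phi_0+\phi_1$. Its ends consist of a cobordism level with $I=-1$, a symplectization level with $I=1$, and a matching. Hence $\phi_0+\phi_1=\partial K+K\partial$. We write $\Phi_E(X)$ for the map on homology.

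\paragraph{Composition}
Let $X=X_2\circ X_1$, where $X_1$ is the upper cobordism. Assume that the pair $(\lambda_0,J_0)$ on the common boundary $Y_0$ is generic and $L$--flat. Choose sieves $E_1,E_2$ and data with small amplitudes, where the first datum equals $J_0$ on a collar of $Y_0$ in $X_1$. Join the two completions by a neck containing $E_2$, to obtain manifolds $\overline X_\rho$. By Lemma \ref{trans} we may assume that both data are generic, and that the glued datum is generic for every large integer $\rho$.

As $\rho\to\infty$, a sequence of $I=0$ currents in $\overline X_\rho$ subconverges to two cobordism levels with $I=0$ and no other level. By Theorem \ref{gluing} and (\ref{parity}), the chain map of $\overline X_\rho$ equals $\phi_2\phi_1$ for large $\rho$.

Fix such a $\rho$, and decrease the amplitudes of $E_2$ to zero along a generic path. Theorem \ref{index} applies along this path, because Lemma \ref{covers} uses only $E_1$. So the chain map changes by a chain homotopy. Now forget the boxes of $E_2$, and reparametrize $s$ so as to squeeze the neck into the collar. An adapted structure is compatible with $d(e^{f(s)}\lambda_0)$ whenever $f'>0$. So we obtain a generic datum on $\overline X$ with sieve $E_1$. Therefore
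\begin{equation}\label{comp}
\Phi_{E_1}(X)=\Phi_{E_2}(X_2)\circ\Phi_{E_1}(X_1).
\end{equation}

\subsection{The trivial cobordism}

\begin{lemma}\label{diagonal}
Consider $(\R\times Y,J^\flat)$ with a sieve whose amplitudes are positive and sufficiently small. Let $\alpha,\beta$ be generators with $\A(\alpha)\le\A(\beta)<L$. If $\beta\ne\alpha$, there is no broken perturbed current from $\alpha$ to $\beta$. If $\beta=\alpha$, there is exactly one, denoted by $C_\alpha$. It is unbroken and rigid, and $I(C_\alpha)=0$.
\end{lemma}
\begin{proof}
As the amplitudes tend to zero, such currents subconverge to a current of zero energy. So for small amplitudes $\beta=\alpha$, and the current is unbroken and lies in thin tubes around $\R\times\alpha$. Then $I=0$ and all $e_B$ vanish. We may therefore treat the orbits of $\alpha$ separately.

A hyperbolic orbit has multiplicity one, and its normal operator is invertible by the choice of $\nu_0$. So $d\F$ is an isomorphism at amplitude zero. By the implicit function theorem and Lemma \ref{onto}, there is a unique nearby solution for small amplitudes, and it is rigid.

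Consider an elliptic orbit of multiplicity $m$. Put $Z=e^{2\pi\zeta/\ell}$ and $\theta'=\theta\ell/2\pi$. The centers of the boxes are distinct positive real numbers $Z_1,\dots,Z_N$. A perturbed current in the tube is a polynomial
\[
W^m+p_1(Z)W^{m-1}+\dots+p_m(Z),\qquad |p_j|=o(|Z|^{j\theta'})\ \text{ as }Z\to0,\infty .
\]
The functions $p_j$ are holomorphic on $\mathbb C^*$, except that $p_m$ has simple poles at the $Z_i$ with prescribed positive residues. By Laurent expansion, a holomorphic function with this decay vanishes. So the unique solution is
\[
p_1=\dots=p_{m-1}=0,\qquad p_m=Z^{\lceil m\theta'\rceil}\sum_{i=1}^N\frac{c_i}{Z-Z_i},
\]
where the constants $c_i>0$ are determined by the residues. The sum has a zero between any two consecutive $Z_i$. It has at most $N-1$ zeros, so they are all simple. Hence the curve is embedded.

Holomorphic normal sections over $C^\circ$ correspond bijectively to holomorphic variations of the $p_j$ over the part of the cylinder below $C^\circ$. Solving $d\F(u)=b$ thus means solving (\ref{linear}) on the whole cylinder with prescribed jumps along the cuts. This problem has a unique decaying solution. So $d\F$ is an isomorphism.
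\end{proof}

\begin{prop}\label{trivial}
For every sieve, a trivial cobordism $[-a,0]\times Y$ with $L$--flat ends induces the inclusion map $\imath$ of Theorem \ref{main}.
\end{prop}
\begin{proof}
Call the cobordism $X_2$ and its sieve $E_2$. Attach $X_1=[0,\eta]\times Y$ on top, with a sieve $E_1$. Take $\eta$ so small that the two ends of $X_1$ have the same complex $ECC^L$. After reparametrizing $s$, the structure $J^\flat$ on $\R\times Y$ is admissible on $\overline X_1$.

Choose a generic datum close to the one in Lemma \ref{diagonal}. By Lemmas \ref{compact} and \ref{onto} and the rigidity of $C_\alpha$, its chain map sends $\alpha$ to $\alpha$ plus terms of lower action. So $\Phi_{E_1}(X_1)$ is invertible.

After another reparametrization, the same datum is a datum for $X_2\circ X_1$. Hence $\Phi_{E_1}(X_2\circ X_1)=\imath\circ\Phi_{E_1}(X_1)$. Comparing with (\ref{comp}) gives $\Phi_{E_2}(X_2)=\imath$.
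\end{proof}

\subsection{Conclusion of the proof}

\paragraph{Proof of part A of Theorem \ref{main}}
\begin{proof}
By Theorem \ref{index} and Section \ref{s:maps}, only the independence of the sieve remains. Write $X=X_2\circ X_1$, where $X_1$ is a thin collar of $Y_+$, and fix a sieve $E_2$ for $X_2$. By (\ref{comp}) and Proposition \ref{trivial}, we have $\Phi_E(X)=\Phi_{E_2}(X_2)$ for every sieve $E$.
\end{proof}

\paragraph{Proof of part B of Theorem \ref{main}}
\begin{proof}
\emph{Step 1: flat ends.} We have proved the homotopy, composition and trivial cobordism properties. A datum for $L$ with small amplitudes is also a datum for $L'<L$, which gives the inclusion property.

Let $J$ be as in the holomorphic curves property. We take three successive limits.
\begin{enumerate}
\item Fix a sieve and amplitudes, and move the sieve towards $s=+\infty$. Use generic data which converge smoothly to $J$ on $X$, to $J^\flat$ on the windows, and to the given amplitudes.
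\item Let the amplitudes tend to zero.
\item Choose layers for which $J^\flat$ tends to $J_+$ uniformly.
\end{enumerate}
There are only finitely many linear maps between the two complexes. After passing to subsequences, all of these data give the same chain map $\phi$. If $\langle\phi\alpha,\beta\rangle\ne0$, we apply Lemma \ref{compact} three times, level by level. This gives a broken $J$--holomorphic current from $\alpha$ to $\beta$ with $I=0$.

Now suppose that all such currents are unbroken, embedded and regular. They have $\ind=I=0$, so they are tidy and countable. By the proof of Proposition \ref{local} they are rigid, and by compactness they are finite in number.

Fix a layer far along the third limit, and amplitudes far along the second. Consider a broken $I=0$ current from $\alpha$ to $\beta$ arising in the first limit. Its level in $\overline X$ must go from $\alpha$ to $\beta$, with no nontrivial symplectization level. Otherwise the last two limits would give a $J$--holomorphic current with more than one level. By Lemma \ref{diagonal}, the level containing the sieve is $C_\alpha$. So the broken current is $(C_\alpha,C)$, where $C$ is one of the given curves. There is exactly one matching, and Theorem \ref{gluing} gives (\ref{naive}).

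\emph{Step 2: comparison of approximations.} Let $(\lambda,J)$ be any generic pair on $Y$. We use approximations from Theorem \ref{taubes} with an action bound well above $L$. Fix $\eta>0$ small compared with the gaps between $L$ and the various actions less than $2L$.

Given two close approximations $\lambda',\lambda''$, give $[-\eta,0]\times Y$ a Liouville form which is $C^1$--close to $e^s\lambda$ and has boundary values $\lambda'$ and $e^{-\eta}\lambda''$. Both ends have the complex $ECC^L(Y,\lambda,J)$. We claim that this cobordism induces the identity when the approximations are close enough.

Consider a sequence of such cobordisms in which the approximations converge. Choose admissible structures converging in $C^0$ to the cylindrical structure given by $J$, and let $\phi_n$ be the chain maps from Step 1. By Lemma \ref{compact}, a coefficient which is nonzero for infinitely many $n$ gives a broken $J$--holomorphic current in $\R\times Y$ with $I=0$. By (I4) it is a union of trivial cylinders. So $\phi_n$ is diagonal for large $n$.

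Compose the cobordism with the analogous one from $e^{-\eta}\lambda''$ to $e^{-2\eta}\lambda'$. By linear interpolation, the result is homotopic to a trivial cobordism. Choose a level $L'$ in the middle of each gap between actions below $L$. By Step 1, $\phi_n$ is injective on each $ECH^{L'}$ and on $ECH^L$. These spaces are finite dimensional, so it is bijective on them. By the five lemma, $\phi_n$ is an isomorphism on the homology of each graded piece of the action filtration. These pieces have zero differential. So every diagonal entry of $\phi_n$ is $1$, which proves the claim.

\emph{Step 3: general ends.} Let $\lambda''_\pm$ be close approximations of $\lambda_\pm$. Extend the differences $e^s(\lambda''_\pm-\lambda_\pm)$ into $X$ by a fixed cutoff function. This gives a Liouville form $\lambda''$ which is $C^1$--close to $\lambda$. We define $\Phi^L(X,\lambda)=\Phi^L(X,\lambda'')$.

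To see that this is well defined, fix other close approximations $\lambda'_\pm$. Attach collars of width $\eta$ as in Step 2 to both sides of $(X,\lambda'')$, with outer boundary values $e^{\pm\eta}\lambda'_\pm$. By Step 2 and composition, the enlarged cobordism induces $\Phi^L(X,\lambda'')$. By linear interpolation, its homotopy class does not depend on $\lambda''_\pm$. So the map is independent of the approximations.

The first four properties now follow from the flat case. For a trivial cobordism we use the same approximation at both ends. For the holomorphic curves property, choose a convergent sequence of approximations and admissible structures $J_n\to J$ in $C^0$. Pass to a subsequence along which the chain maps from Step 1 are constant, and apply Lemma \ref{compact}.
\end{proof}

\paragraph{Proof of Corollary \ref{inv}}
\begin{proof}
Given generic $J$ and $J'$, use the cobordism $[-\eta,0]\times Y$ with $J$ at the top and $J'$ at the bottom. For small $\eta$ it gives a map $ECH^L(Y,\lambda,J)\to ECH^L(Y,\lambda,J')$. By the composition and trivial cobordism properties, these maps do not depend on $\eta$, compose correctly, and equal the identity when $J'=J$. So they are canonical isomorphisms.

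Now let $\lambda'=e^f\lambda$. Multiplying a contact form by a positive constant does not change its complex, so we may assume that $f<0$. The region $\{f\le s\le0\}$ in the symplectization is an exact cobordism from $\lambda$ to $\lambda'$. By the inclusion property, it induces a map on $ECH=\varinjlim ECH^L$. Such regions compose to regions of the same kind, and a constant $f$ gives the identity. So these maps are canonical isomorphisms. They preserve the class in $H_1(Y)$ by the holomorphic curves property.
\end{proof}

\end{document}
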